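\documentclass[12pt]{article}
\usepackage[margin=24truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}
\newcommand{\Drig}{D_{\mathrm{rig}}}
\newcommand{\rhob}{\overline{\rho}}
\newcommand{\Db}{\overline{D}}
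\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}
\textbf{On slopes on the trianguline variety and their applications to the automorphy lifting theorem and the Breuil--M\'ezard conjecture for $\GL_2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a short proof of Matsumoto's automorphy lifting theorem and of the cases of the Breuil--M\'ezard conjecture for $\GL_2(\Q_{p^2})$ which accompany it. The proof needs no restriction on the $p$-adic fields or on the Serre weights, so it gives the Breuil--M\'ezard conjecture for $\GL_2(K)$ for every finite extension $K/\Q_p$ with $p \ge 5$. An elementary estimate for $(\varphi,\Gamma)$-modules shows that the trianguline variety is finite over a Fredholm hypersurface. A descent on slopes then reduces every regular weight to the known potentially Barsotti--Tate case. We use neither perfectoid Shimura varieties nor the $p$-adic Langlands correspondence.
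\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Throughout, $p \ge 5$ is a prime, and an isomorphism $\iota : \overline{\Q}_p \cong \mathbb{C}$ is fixed.

For two-dimensional Galois representations which are potentially Barsotti--Tate at $p$, automorphy lifting theorems and the Breuil--M\'ezard conjecture are known over arbitrary $p$-adic fields \cite{KisFF, Gee, BLGG1, GK}. In arbitrary regular weight they were first proved when the $p$-adic fields equal $\Q_p$, by Kisin \cite{KisFM} and then by Emerton, Pa\v{s}k\=unas, Hu--Tan and Tung. These proofs depend on the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$.

Matsumoto \cite{Mat} reached $\Q_{p^2}$, under a condition on Serre weights, by extending Pan's classicality theorem \cite{Pan2} to unitary Shimura surfaces. His proof uses geometric Sen theory, Fontaine operators on perfectoid Shimura varieties, the torsion cohomology of Rapoport--Zink spaces, and a big $R=T$ theorem deduced from Gelfand--Kirillov dimensions. Jiang \cite{Jia1, Jia2} has since carried out Pan's strategy for Hilbert modular varieties by means of analytic stacks. He obtains a lifting theorem when $p$ is inert and the residual representation is semisimple and generic at $p$, with further conditions away from $p$. Dieulefait \cite{Die} deduces modularity from potential modularity, which he takes as a hypothesis, using the lifts constructed in \cite{EGPZ}.

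In this paper we deduce the case of arbitrary weight directly from the potentially Barsotti--Tate case. The new part of the argument is local and concerns only Galois representations.

\subsection{Main results}

Let $F$ be a totally real or CM field, with maximal totally real subfield $F^+$. We assume that $\zeta_p \notin F$, and that $[F(\zeta_5):F]=4$ if $p=5$. Both assumptions hold when $p$ is unramified in $F$.

\begin{thm}[Automorphy lifting theorem]\label{ALT}
Let $\rho : G_F \to \GL_2(\overline{\Q}_p)$ be a continuous representation with the following properties.
\begin{enumerate}
\item If $F$ is totally real, $\rho$ is totally odd. Otherwise $\rho$ carries a perfect symmetric $G_F$-equivariant pairing $\rho \times \rho^c \to \chi|_{G_F}$, where $\chi$ is a continuous character of $G_{F^+}$ taking the same value on all complex conjugations.
\item $\rho$ ramifies at only finitely many places.
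\item At each $p$-adic place, $\rho$ is de Rham with regular Hodge--Tate weights.
\item $\rhob|_{G_{F(\zeta_p)}}$ is absolutely irreducible.
\item $\rhob \cong \overline{r_\iota(\pi_0)}$ for an essentially conjugate self-dual cohomological cuspidal automorphic representation $\pi_0$ of $\GL_2(\mathbb{A}_F)$.
\end{enumerate}
Then $\rho \cong r_\iota(\pi)$ for an essentially conjugate self-dual cohomological cuspidal automorphic representation $\pi$ of $\GL_2(\mathbb{A}_F)$.
\end{thm}

\begin{rem}
(1) \ The automorphy lifting theorem of \cite{Mat} is the case where every $p$-adic completion of $F$ is $\Q_p$ or $\Q_{p^2}$, and the Serre weights at the places of degree two satisfy $2 \le k_1-k_2 \le p-5$.

(2) \ The Galois representation in the classicality theorem of \cite{Mat} satisfies conditions 1--5, so its automorphy also follows. We do not recover the classicality theorem of \cite{Jia2}, which does not assume condition 4.
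\end{rem}

\begin{thm}[Potential automorphy theorem]\label{PA}
If $\rho$ satisfies conditions 1--4 of Theorem \ref{ALT}, then its conclusion holds over some finite Galois CM extension of $F$.
\end{thm}

Let $K/\Q_p$ be finite and let $\overline{r} : G_K \to \GL_2(\overline{\F}_p)$ be continuous. For a weight $\lambda$, an inertial type $\tau$ and $* \in \{\mathrm{crys},\mathrm{ss}\}$, we have the potentially crystalline or potentially semistable lifting ring $R^{*,\lambda,\tau}_{\overline r}$ of \cite{KisPST}. We also have the locally algebraic type $\sigma^*(\lambda,\tau)$ of $\GL_2(\cO_K)$, see \cite{GK} and \cite[\S 8.2]{EG2}. Write $n_k^*(\lambda,\tau)$ for the multiplicity of a Serre weight $k$ in the reduction of $\sigma^*(\lambda,\tau)$, and $e$ for the Hilbert--Samuel multiplicity. By \cite[Theorem A]{GK}, there are unique integers $\mu_k(\overline r)$ for which the formula below holds whenever $\lambda=0$ and $*=\mathrm{crys}$.

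\begin{thm}[Breuil--M\'ezard conjecture for $\GL_2(K)$]\label{BM}
For all $K$, $\overline r$, $\lambda$, $\tau$ and $*$,
\[ e(R^{*,\lambda,\tau}_{\overline r}/\varpi) = \sum_k n_k^*(\lambda,\tau)\,\mu_k(\overline r). \]
\end{thm}

\subsection{Strategy of proof}

After a solvable base change, $\rho$ is semistable at $p$, hence trianguline. Breuil, Hellmann and Schraen \cite{BHS1} showed that the patched eigenvariety is a union of irreducible components of the trianguline variety $\Xtri$, up to factors coming from outside $p$. They conjectured that no component is missing, and related this conjecture to automorphy lifting. We prove their conjecture in rank two. Call a point of $\Xtri$ automorphic if it lies on the patched eigenvariety.

\medskip
\emph{Step 1.} If the parameter of a trianguline representation stays in a fixed affinoid, then its reduction modulo $p$ has bounded height, however ramified the coefficients are (Proposition \ref{bounded}). The reason is that $\Gamma$ acts by isometries which are close to the identity on both graded pieces.

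\emph{Step 2.} By Step 1 and the dimension of the Emerton--Gee stack, $\Xtri$ is finite over a Fredholm hypersurface, just as an eigenvariety is. Hence every component has smooth points with the Hodge--Tate weights of a weight two form, and with slope almost as small as the component allows (Propositions \ref{special} and \ref{smooth}).

\emph{Step 3.} Such a point is potentially Barsotti--Tate, or else it has a companion point whose slope is smaller by at least $1$. In the first case it is automorphic. In the second case it is automorphic as soon as its companion is. A non-automorphic point would therefore lead to points of negative slope, and there are none (Theorem \ref{all}).

\medskip
Several ideas here are borrowed. Moving along an eigencurve to points of weight two near the boundary of weight space is familiar from \cite{BK, LWX, NT}, where the Fredholm series comes from a compact Hecke operator \cite{CM}. The alternative in Step 3 is the Galois form of Coleman's use of the theta operator \cite{Col}. Lemma \ref{psi} adapts the analysis of $\gamma-1$ on the kernel of $\psi$ in \cite{CC}, and our bounded modules are variants of the weak Wach modules of \cite{EG2}. An automorphic analogue of Step 1 is in \cite{Pan1}. Proposition \ref{smooth} is an instance of the local theory of \cite{BHS3}, which we prove directly. Our contributions are the uniform bound in Step 1, the resulting Fredholm property on the Galois side, and the descent.

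Besides the standard theory of $(\varphi,\Gamma)$-modules and of automorphic Galois representations, the inputs are Theorems \ref{EG}, \ref{BT} and \ref{patching}. For one residual image at $p=5$, we obtain Theorem \ref{BT} from results on Hilbert modular forms of weights one and two. No result of \cite{Mat, Jia1, Jia2, Die} is used.

\subsection{Organization of this paper}

Section 2 collects facts on $(\varphi,\Gamma)$-modules. Sections 3, 4 and 5 carry out Steps 1, 2 and 3. The three theorems above are deduced in section 6.

\subsection{Notations}

The coefficient field $E/\Q_p$ is finite, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge it freely, in particular to make any irreducible component under discussion geometrically irreducible. Points of rigid spaces have values in finite extensions $E'/E$.

In sections 2--4, $K/\Q_p$ has degree $d$ and uniformizer $\varpi_K$, and $\Sigma=\Hom(K,E)$. The valuation $\ord$ on $\overline{\Q}_p$ is normalized by $\ord(\varpi_K)=1$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $+1$, and uniformizers correspond to geometric Frobenius elements. By \emph{potentially Barsotti--Tate} we mean potentially crystalline with weights $\{0,-1\}$ in every embedding.

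Let $\cT$ be the rigid space of continuous characters of $K^\times$. It is smooth of dimension $d+1$. A character $\delta$ has weights $\wt_\kappa(\delta)$ for $\kappa\in\Sigma$ and slope $\slp(\delta)=\ord\delta(\varpi_K)$. For $k\in\Z^\Sigma$ we put $x^k=\prod_\kappa\kappa^{k_\kappa}\in\cT$, which has slope $|k|=\sum k_\kappa$. Subsets of $\Sigma$ are identified with their indicator functions.

\section{Preliminaries on $(\varphi,\Gamma)$-modules}

\subsection{Period rings}

The references for this subsection are \cite{CC, Ber1, Cz}. Put $\Gamma=\mathrm{Gal}(K(\zeta_{p^\infty})/K)$ and $H=G_{K(\zeta_{p^\infty})}$. Let $v$ be the valuation of $\mathbb{C}_p^\flat$ and $\cO^\flat$ its valuation ring. Let $\zeta=(1,\zeta_p,\zeta_{p^2},\dots)\in\cO^\flat$, and let $\mathbf{E}_K=k'((u))\subset\mathbb{C}_p^\flat$ be the field of norms. For $s>0$, let $\widetilde{\cR}^s$ be the extended Robba ring of the interval $(0,s]$. It carries the $G_K$-invariant valuation
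\[ w_s\Big(\sum p^i[y_i]\Big)=\inf_i\,(i+s\,v(y_i)). \]
The Frobenius $\varphi:\widetilde\cR^{ps}\to\widetilde\cR^s$ is bijective and $w_s(\varphi y)=w_{ps}(y)$.

Let $\mathbf{A}^\dagger\subset W(\mathbb{C}_p^\flat)$ be the overconvergent Cohen ring of $\mathbf{E}_K^{\mathrm{sep}}$. If $y\in\mathbf{A}^\dagger$ has reduction $\overline y\neq0$, then $w_s(y)=s\,v(\overline y)$ for small $s$. As $w_s(y)$ is concave in $s$, it follows that
\begin{equation}\label{reduction}
s\,v(\overline y)\ge w_s(y)\qquad\text{for all } y\in\mathbf{A}^\dagger\cap\widetilde\cR^s.
\end{equation}
The Robba ring of $K$ is the union of subrings $\cR_K^s\subset\widetilde\cR^s$, for $s$ small. The ring $\cR^s_K$ consists of Laurent series over $W(k')[1/p]$ in a lift $U$ of $u$, and $w_s$ is a Gauss valuation on it. Moreover $\cR_K^s=\bigoplus_{j=0}^{p-1}[\zeta]^j\varphi(\cR_K^{ps})$. We write $\cR^s=\cR^s_K\otimes_{\Q_p}E'$ and $\cR=\bigcup\cR^s$.

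Let $V$ be a representation of $G_K$ over $E'$, and $T\subset V$ a stable $\cO_{E'}$-lattice. The module $D^\dagger(T)=(\mathbf{A}^\dagger\otimes_{\Z_p}T)^H\subset\Drig(V)$ is \'etale. Its reduction modulo $p$ is $\Db(T/pT)$, where $\Db(W)=(\mathbf{E}_K^{\mathrm{sep}}\otimes_{\F_p}W)^H$.

We give $V$ the valuation for which an $\cO_{E'}$-basis of $T$ is orthonormal, with $p$ of valuation $1$. We again write $w_s$ for the tensor product valuation on $\widetilde\cR^s\otimes_{\Q_p}V$. It is $G_K$-invariant. It differs by less than $1$ from the minimum of the valuations of the coordinates in a $\Z_p$-basis of $T$.

\subsection{The trianguline variety}

For $\delta\in\cT$, let $\cR(\delta)$ be the associated $(\varphi,\Gamma)$-module of rank one. We write $t^k\cR(\delta)\cong\cR(\delta x^k)$ for its standard submodules, $k\in\Z_{\ge0}^\Sigma$. The following facts are in \cite{Ked, Nak} and \cite[\S\S 4.4, 6.2]{KPX}.

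\begin{prop}\label{coh}
Let $D$ be a $(\varphi,\Gamma)$-module over $\cR$.
\begin{enumerate}
\item $D$ has Euler characteristic $-d\cdot\mathrm{rank}\,D$. The group $H^0(\cR(\delta))$ (resp. $H^2(\cR(\delta))$) is a line if $\delta=x^{-k}$ (resp. $\delta=\varepsilon x^k$) for some $k\ge0$, and is zero otherwise.
\item For $J\subset\Sigma$, the dimension of $H^0(\cR(\delta)/t^J)$ is the number of $\kappa\in J$ with $\wt_\kappa(\delta)=0$.
\item A nonzero map $\cR(\delta)\to D$ is injective, and the saturation of its image is $\cR(\delta x^{-k})$ for some $k\ge0$. If $D$ is \'etale, then $|k|\le\slp(\delta)$.
\item The cohomology of a family of $(\varphi,\Gamma)$-modules over an affinoid is computed by a perfect complex in degrees $[0,2]$, compatibly with base change.
\end{enumerate}
\end{prop}

A representation $r$ is \emph{trianguline with parameter} $(\delta_1,\delta_2)$ if there is an exact sequence $0\to\cR(\delta_1)\to\Drig(r)\to\cR(\delta_2)\to0$. The parameter is \emph{regular} if $H^0$ and $H^2$ vanish for both $\cR(\delta_1/\delta_2)$ and $\cR(\delta_2/\delta_1)$.

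Fix $\overline r:G_K\to\GL_2(\F)$. Let $R^\square$ be its universal lifting ring and $\fX=(\Spf R^\square)^{\mathrm{rig}}$. The trianguline variety $\Xtri\subset\fX\times\cT^2$ is the reduced Zariski closure of the set of $(r,\delta_1,\delta_2)$ such that $r$ is trianguline with regular parameter $(\delta_1,\delta_2)$. It is equidimensional of dimension $3d+4$ by \cite[Th\'eor\`eme 2.6]{BHS1}. For $z=(r,\delta_1,\delta_2)\in\Xtri$ we put $\slp(z)=\slp(\delta_1)$.

\begin{lem}\label{points}
Let $z=(r,\delta_1,\delta_2)\in\Xtri$. Then $\det r=\delta_1\delta_2$, the $\kappa$-Sen weights of $r$ are $\wt_\kappa(\delta_1)$ and $\wt_\kappa(\delta_2)$, and $\Hom(\cR(\delta_1),\Drig(r))\ne0$. Consequently $r$ is trianguline with parameter $(\delta_1x^{-k},\delta_2x^k)$ for some $k\ge0$ with $|k|\le\slp(z)$. In particular $\slp(z)\ge0$.
\end{lem}

\begin{proof}
The first three conditions are Zariski closed, the third by 4 of Proposition \ref{coh}. The rest follows from 3 of that proposition.
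\end{proof}

\section{Reductions of trianguline representations}

In this section $\mathcal{U}\subset\cT^2$ is an affinoid open subset. We consider all $E'$, all trianguline $V$ over $E'$ with parameter in $\mathcal{U}$, and all stable lattices $T\subset V$. The constants will depend only on $K$ and $\mathcal{U}$. For $1\ne\gamma\in\Gamma$, put $a(\gamma)=v(\gamma(\zeta)/\zeta-1)$.

\subsection{Two estimates}

\begin{lem}\label{analytic}
There are $1\ne\gamma\in\Gamma$ with $\varepsilon(\gamma)\equiv1\pmod p$, a real number $\mu>a(\gamma)/p$ and an irrational $s_0>0$ with the following property. For every $V$, the module $\Drig(V)$ has a basis in which the matrices of $\varphi$ and $\gamma$ lie in $\GL_2(\cR^{s_0})$. For irrational $s\le s_0$, the $\cR^s$-span $D^s$ of this basis lies in $\widetilde\cR^s\otimes V$, and for every $T$
\begin{equation}\label{gain}
w_s((\gamma-1)y)\ge w_s(y)+s\mu\qquad(y\in D^s).
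\end{equation}
\end{lem}

\begin{proof}
Let $\delta_1,\delta_2$ be the universal characters over $A=\cO(\mathcal{U})$. By 4 of Proposition \ref{coh}, there are finitely many cochains of $\cR_A(\delta_1/\delta_2)$ such that each extension class at each point of $\mathcal{U}$ is represented by a linear combination of their specializations. So all the triangulations are defined over $\cR^{s_0}$ for a single $s_0$. Let $\mathbf{e}$ be a basis adapted to the triangulation, with $\varphi(\mathbf{e})=\mathbf{e}P$. It lies in $\widetilde\cR^s\otimes V$ for some $s$, and then for $s=s_0$ by repeated use of $\mathbf{e}=\varphi^{-1}(\mathbf{e}P)$. In what follows we decrease $s_0$ finitely many times.

Write $\delta_i$ as an unramified character times a Galois character $\eta_i:G_K\to (A^\circ)^\times$. The unramified factor does not affect the action of $\Gamma$. To prove (\ref{gain}) we may replace $K$ by a finite extension, since this only enlarges $D^s$ and shrinks $\Gamma$. So we may assume $\eta_i\equiv1\pmod p$. Then $\eta_i=\exp(\sum_j\alpha_{ij}\ell_j)$, where $\alpha_{ij}\in pA^\circ$ and the $\ell_j$ form a basis of $\Hom(G_K,\Z_p)$. By overconvergence, there are $\beta_j\in\mathbf{A}^\dagger$ with $h\beta_j=\beta_j-\ell_j(h)$ for $h\in H$, and we may assume $w_s(\beta_j)\ge-1/4$ for $s\le s_0$. The period $\exp(\sum_j\alpha_{ij}\beta_j)$ then converges. It gives a generator $e_i$ of the family $\cR_A(\delta_i)$, which we may assume to be a generator at radius $s_0$, such that
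\[ w_s(ge_i/e_i-1)\ge 3/4\qquad (g\in\Gamma,\ s\le s_0). \]

Write $\zeta-1=h(u)$ with $h\in k'[[X]]$. The derivative $h'$ is nonzero, since $\mathbf{E}_K$ is separable over $\F_p((\zeta-1))$. For $\gamma_0\in\Gamma$ close to $1$, Taylor's formula gives $a(\gamma_0)=v(h'(u))+v(\gamma_0u-u)$. Thus $b=v(\gamma_0u/u-1)$ differs from $a(\gamma_0)$ by a constant. Choose $\gamma_0\neq1$ so close to $1$ that it fixes $k'$ and $\zeta_p$ and that $2b>a(\gamma_0)$. We may assume $w_s(\gamma_0U/U-1)=sb\le1/2$ for $s\le s_0$.

The ring $\cR^s$ is a product of rings of Laurent series over $E'$. The corresponding decomposition of $D^s$ is orthogonal and $\gamma_0$-stable, so we work in one factor. Let $L$ be its field of fractions. As $s$ is irrational, a nonzero Laurent series $f$ has a unique dominant monomial. Hence $w_s(fy)=w_s(f)+w_s(y)$, and $w_s$ extends to $L\otimes D^s$. We also have $w_s(\gamma_0f/f-1)\ge sb$ for all $f\in L^\times$.

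Put $N=\gamma_0-1$. Since $\gamma_0$ is an isometry, $N$ does not decrease $w_s$. By the estimates above it increases $w_s$ by at least $sb$ on the line $Le_1$. For arbitrary $y$, computing modulo this line gives $\gamma_0y=fy+y'$ with $w_s(f-1)\ge sb$ and $y'\in Le_1$. Again because $\gamma_0$ is an isometry, $w_s(y')\ge w_s(y)$. Therefore
\[ w_s(N^2y)=w_s\big(N((f-1)y)+Ny'\big)\ge w_s(y)+sb. \]
Let $\gamma=\gamma_0^p$. We have $\gamma-1\in N^p+p\Z[N]$, with $p\ge5$ and $2sb\le1$. So (\ref{gain}) holds with $\mu=2b$, and $\mu>a(\gamma_0)=a(\gamma)/p$.
\end{proof}

Put $a=a(\gamma)$ and $\xi=\gamma[\zeta]/[\zeta]$. Note that $\xi$ is in the image of $\varphi$. Decreasing $s_0$ again, we may assume that for $s\le s_0/p$ the element $\xi-1$ is a unit of $\varphi(\cR_K^{ps})$ with $w_s(\xi-1)=sa$.

\begin{lem}\label{psi}
Let $y\in D^{s_0/p^n}$, and write $y=\sum_{0\le j<p^n}[\zeta]^j\varphi^n(y_j)$ with $y_j\in D^{s_0}$. Then $w_{s_0}(y_j)\ge w_{s_0/p^n}(y)-s_0a$ for all $j$.
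\end{lem}

\begin{proof}
Let $s=s_0/p^i$ with $i\ge1$. The operator $\Theta=(\xi-1)^{-1}(\gamma-1)$ on $D^s$ decreases $w_s$ by at most $sa$. It preserves each summand of $D^s=\bigoplus_{j=0}^{p-1}[\zeta]^j\varphi(D^{ps})$, because for $m\in\varphi(D^{ps})$
\[ \Theta([\zeta]^jm)=[\zeta]^j\Big(\frac{\xi^j-1}{\xi-1}\,m+\xi^j\,\frac{(\gamma-1)m}{\xi-1}\Big). \]
By (\ref{gain}) at radius $ps$, we have $w_s((\gamma-1)m)\ge w_s(m)+ps\mu$. Since $p\mu>a$, the operator $\Theta-j$ strictly increases $w_s$ on the $j$-th summand.

Let $m=\sum m_j$ be the decomposition of a nonzero element of $D^s$, and choose $j$ with $w_s(m_j)$ minimal. Modulo $p$, the polynomial $Q(X)=1-(X-j)^{p-1}$ is the indicator function of $j$. Hence $w_s(Q(\Theta)m-m_j)>w_s(m_j)$, and so
\[ w_s(m_j)=w_s(Q(\Theta)m)\ge w_s(m)-(p-1)sa. \]
Apply this for $i=n,n-1,\dots,1$. The total loss is less than $s_0a$.
\end{proof}

\subsection{Bounded Galois modules}

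For a finite $\F_p[G_K]$-module $W$, put $\Lambda(W)=\cO^\flat\otimes W$. A $k'[[u]]$-lattice $\fM\subset\Db(W)$ is determined by its $\cO^\flat$-span, since $\fM=\cO^\flat\fM\cap\Db(W)$.

\begin{dfn}
Let $c\ge0$ be an integer and let $1\neq g\in\Gamma$ act trivially on $k'[[u]]/u^2$. We call $W$ \emph{$(c,g)$-bounded} if there is a lattice $\fM\subset\Db(W)$ with
\[ u^c\Lambda(W)\subset\cO^\flat\fM\subset\Lambda(W),\qquad (g-1)\fM\subset u\fM. \]
\end{dfn}

This property passes to direct sums, submodules and quotients, by taking sums, intersections and images of lattices. So $R^\square/\varpi$ has a largest quotient $R^{c,g}$ all of whose Artinian quotients carry $(c,g)$-bounded representations \cite{Ram}.

\begin{prop}\label{bounded}
There is a pair $(c,g)$, depending only on $\mathcal{U}$, such that $T/pT$ is $(c,g)$-bounded for every $V$ and $T$.
\end{prop}

\begin{proof}
Put $\Lambda=\Lambda(T/pT)$, and let $v$ also denote the valuation on $\mathbb{C}_p^\flat\otimes T/pT$ with unit ball $\Lambda$. Choose finitely many $m\in D^\dagger(T)$ such that the $\cO^\flat$-span of their reductions contains $\Lambda$. For $n$ large, depending on $T$, each $m$ lies in $D^{s_0/p^n}$ and satisfies $w_{s_0/p^n}(m)\ge-1$. Write $m=\sum_j[\zeta]^j\varphi^n(m_j)$. Since $D^\dagger(T)$ is \'etale, $m_j\in D^\dagger(T)\cap D^{s_0}$. By Lemma \ref{psi}, (\ref{gain}) and (\ref{reduction}),
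\begin{equation}\label{modp}
v((\gamma-1)^i\,\overline{m}_j)\ge i\mu-a-2/s_0\qquad(i\ge0).
\end{equation}

Let $\fM_0$ be the $k'[[u]]$-span of all the $\overline m_j$. We have $\varphi^{-n}(\overline m)=\sum_j\zeta^{j/p^n}\overline m_j$ and $\varphi^{-n}(\Lambda)=\Lambda$. Hence $\Lambda\subset\cO^\flat\fM_0$. By (\ref{modp}) with $i=0$, we have $\cO^\flat\fM_0\subset u^{-c}\Lambda$ as soon as $c\,v(u)\ge a+2/s_0$.

Take $g=\gamma^q$, where $q$ is a power of $p$ so large that $q\mu\ge v(u)+a+2/s_0$ and $g$ is trivial on $k'[[u]]/u^2$. Since $g-1=(\gamma-1)^q$ in characteristic $p$, the elements $(g-1)\overline m_j$ lie in $u\Lambda\cap\Db(T/pT)\subset u\fM_0$. So $\fM=u^c\fM_0$ has the required properties.
\end{proof}

\subsection{The dimension of the bounded locus}

Let $\mathcal{X}$ be the Emerton--Gee stack of rank two. For an $\F$-algebra $A$, the groupoid $\mathcal{X}(A)$ consists of the projective \'etale $(\varphi,\Gamma)$-modules of rank two over $(k'\otimes A)((u))$, with $\Gamma$ acting continuously for the $u$-adic topology.

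\begin{thm}[{\cite[Theorem 1.2.1, Proposition 3.6.3, \S 8.3]{EG2}}]\label{EG}
The reduced substack $\mathcal{X}_{\mathrm{red}}$ is of finite type over $\F$ and has dimension $d$. Its pullback along the versal morphism $\Spf R^\square\to\mathcal{X}$ is $\Spf R^{\mathrm{alg}}$, for a quotient $R^{\mathrm{alg}}$ of $R^\square/\varpi$ of dimension $d+4$.
\end{thm}

\begin{prop}\label{algebraic}
For every $(c,g)$, the set $\Spec R^{c,g}$ is contained in $\Spec R^{\mathrm{alg}}$.
\end{prop}

\begin{proof}
Every non-maximal prime of $R^{c,g}$ is an intersection of primes of dimension one. So it suffices to show that every local map $R^{c,g}\to A=\F'[[X]]$, with $\F'/\F$ finite, factors through $R^{\mathrm{alg}}$. Let $W_n=(A/X^n)^2$ be the resulting Galois modules, which are $(c,g)$-bounded. We construct an object of $\mathcal{X}(A)$ which reduces to $\Db(W_n)$ for all $n$. Since $A$ is reduced, this object lies in $\mathcal{X}_{\mathrm{red}}(A)$, and the proposition follows.

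Put $\Lambda_n=\Lambda(W_n)$, $\fN_n=\Db(W_n)\cap\Lambda_n$ and $\fN=\varprojlim\fN_n$. These are stable under $A$, $\varphi$ and $\Gamma$. For $n'\ge n$, the image of $\fN_{n'}$ in $\fN_n$ spans a module containing $u^c\Lambda_n$. By compactness, the image $\fN'_n$ of $\fN$ in $\fN_n$ contains $u^c\fN_n$. Thus
\begin{equation}\label{sandwich}
u^{2c}\Lambda_n\subset\cO^\flat\fN_n'\subset\Lambda_n.
\end{equation}
The functor $W\mapsto\Db(W)\cap\Lambda(W)$ is left exact. So $X$ is injective on $\fN$ and $\fN/X^n=\fN_n'$. In particular $\fN$ is finite over the regular ring $(k'\otimes\F')[[u,X]]$, and $X,u$ is a regular sequence on it. Hence $\fN$ is projective, and $\fN[1/u]/X^n=\Db(W_n)$.

Applying $\varphi$ to (\ref{sandwich}) gives $u^{2pc}\fN_n'\subset k'[[u]]\varphi(\fN'_n)$ for all $n$. So $u^{2pc}$ kills the cokernel of $\varphi^*\fN\to\fN$, and $\fN[1/u]$ is \'etale. Finally, if $\fM$ is a lattice as in the definition for $W_n$, then $u^c\fM\subset\fN_n'\subset u^{-c}\fM$. Hence $(g-1)^{2c+i}\fN\subset u^i\fN$ for all $i\ge0$, so $\Gamma$ acts continuously. Thus $\fN[1/u]\in\mathcal{X}(A)$.
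\end{proof}

\section{Points of weight two on the trianguline variety}

\subsection{Finiteness over a Fredholm hypersurface}

Choose $f_1,\dots,f_{d+4}$ in the maximal ideal $\mathfrak{m}$ of $R^\square$ such that $R^{\mathrm{alg}}/(f_1,\dots,f_{d+4})$ is Artinian. Let $\mathbb{U}$ be the open unit disc and $\mathcal{W}$ the space of characters of $\cO_K^\times$. Define
\begin{gather*}
\Phi:\Xtri\to\mathbb{U}^{d+4}\times\mathcal{W}^2\times\mathbb{G}_m,\\
(r,\delta_1,\delta_2)\mapsto\big((f_i(r))_i,\ \delta_1|_{\cO_K^\times},\ (\delta_2x^\Sigma)|_{\cO_K^\times},\ \delta_1(\varpi_K)^{-1}\big).
\end{gather*}

\begin{prop}\label{finite}
The morphism $\Phi$ is finite.
\end{prop}

\begin{proof}
Let $\mathcal{V}$ be an affinoid open subset of the target. Since $\delta_2=\det r/\delta_1$, the space $\Phi^{-1}(\mathcal{V})$ is closed in $\fX\times\mathcal{V}$, and on it $(\delta_1,\delta_2)$ stays in an affinoid. By Lemma \ref{points}, the representations $r$ which occur are trianguline with parameters in finitely many translates of this affinoid. By Proposition \ref{bounded}, there is one pair $(c,g)$ such that all the maps $r:R^\square\to\cO_{E'}/\varpi$ factor through $R^{c,g}$. By Proposition \ref{algebraic}, some power $\mathfrak{m}^n$ vanishes in $R^{c,g}/(f_1,\dots,f_{d+4})$. Therefore
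\[ |f(r)|^n\le\max\big(|\varpi|,|f_1(r)|,\dots,|f_{d+4}(r)|\big)\qquad(f\in\mathfrak{m}). \]
The right side is bounded away from $1$ on $\Phi^{-1}(\mathcal{V})$. Embedding $\fX$ in some $\mathbb{U}^N$, we see that $\Phi^{-1}(\mathcal{V})$ is closed in $\mathbb{U}^N\times\mathcal{V}$ and lies in the product of $\mathcal{V}$ with a smaller closed polydisc. So it is affinoid and proper over $\mathcal{V}$, hence finite.
\end{proof}

\begin{dfn}
A point $(r,\delta_1,\delta_2)\in\Xtri$ is \emph{special} if $\chi_1=\delta_1|_{\cO_K^\times}$ and $\chi_2=(\delta_2x^\Sigma)|_{\cO_K^\times}$ are distinct characters of finite order.
\end{dfn}

\begin{prop}\label{special}
Let $Z$ be an irreducible component of $\Xtri$, let $z\in Z$ and let $\eta>0$. Then $Z$ contains a special point $z'$ with $\slp(z')<\slp(z)+\eta$.
\end{prop}

\begin{proof}
Write $\cO_K^\times$ as the product of a finite group and $\Z_p^d$. The values of a character on a basis of $\Z_p^d$, minus $1$, are coordinates on each connected component of $\mathcal{W}$. So $Z$ maps to $\mathbb{B}\times\mathbb{G}_m$, where $\mathbb{B}$ is an open polydisc with coordinates $b=(b_1,\dots,b_{3d+4})$. Let $Y$ be the coordinate on $\mathbb{G}_m$. By Proposition \ref{finite} and a comparison of dimensions, $\Phi(Z)$ is a hypersurface. Since slopes are nonnegative, it avoids the region $|Y|<1$, so it is closed in $\mathbb{B}\times\mathbb{A}^1$.

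We claim that $\Phi(Z)$ is the zero set of an entire series $P=1+\sum_{n\ge1}c_n(b)Y^n$. Take a closed polydisc $\mathbb{B}'\subset\mathbb{B}$, and extend scalars to make it a unit polydisc. Tate algebras are factorial, so over $\mathbb{B}'\times\{|Y|\le p^i\}$ the radical ideal of $\Phi(Z)$ has a generator $P_i$. We normalize it by $P_i(b,0)=1$. The ratio $P_{i+1}/P_i$ is a unit with constant term $1$, so $|P_{i+1}/P_i-1|\le p^{j-i}$ on $|Y|\le p^j$ for $j\le i$. Hence the $P_i$ converge to a generator over $\mathbb{B}'\times\mathbb{A}^1$. The normalized generator is unique, because units on $\mathbb{B}'\times\mathbb{A}^1$ do not depend on $Y$. So these generators glue and are defined over $E$, which proves the claim.

By the theory of Newton polygons,
\begin{equation}\label{newton}
\min\{\slp(z') : z'\in Z\text{ lies over }b\}=\min_{n\ge1}\frac{\ord c_n(b)}{n}\qquad(b\in\mathbb{B}).
\end{equation}
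In particular each $c_n$ is bounded by $1$, so $c_n\in\cO[[b]]$. Applying (\ref{newton}) at the image of $z$, we find $n$ such that $c_n=\varpi^m h$, where $h\in\cO[[b]]$ is nonzero modulo $\varpi$ and $\ord(\varpi^m)\le n\slp(z)$.

Let $b^\alpha$ be the lexicographically smallest monomial of $h$ modulo $\varpi$. Choose $b'$ such that the $1+b_i'$ are $p$-power roots of unity of distinct orders, with
\[ \ord(b'_i)>\sum_{j>i}\alpha_j\ord(b'_j)\ \text{ for all } i,\qquad \sum_i\alpha_i\ord(b'_i)<\min(\eta,\ord\varpi). \]
It is enough to take the orders large and rapidly increasing. Then $b^\alpha$ is the unique dominant term of $h$ at $b'$, so $\ord h(b')<\eta$. By (\ref{newton}), some $z'\in Z$ over $b'$ has slope less than $\slp(z)+\eta$. Every point over $b'$ is special.
\end{proof}

\subsection{Structure at special points}

\begin{prop}\label{smooth}
Let $z=(r,\delta_1,\delta_2)\in\Xtri$ be special.
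\begin{enumerate}
\item $r$ is trianguline with parameter $(\delta',\delta'')=(\delta_1x^{-J},\delta_2x^J)$ for a subset $J\subset\Sigma$.
\item If $J$ is empty, $r$ is potentially Barsotti--Tate of inertial type $\chi_1\oplus\chi_2$.
\item The point $z^J=(r,\delta',\delta'')$ lies in $\Xtri$, and $\slp(z^J)=\slp(z)-|J|$.
\item $\Xtri$ is smooth at $z$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $k$ as in Lemma \ref{points}. Comparing Sen weights gives $\{-k_\kappa,k_\kappa-1\}=\{0,-1\}$, so $k_\kappa\in\{0,1\}$. This proves 1.

Suppose that $J$ is empty. Both graded pieces are de Rham, and in each embedding the subobject has the larger weight. So $r$ is de Rham, because $H^1(G_K,B_{\mathrm{dR}}^+(1))=0$. The monodromy operator vanishes because $\chi_1\ne\chi_2$. This proves 2.

The character $\chi_1/\chi_2$ is not algebraic. Hence $H^0$ and $H^2$ vanish for all algebraic twists of $\cR(\delta'/\delta'')$ and $\cR(\delta''/\delta')$. In particular $(\delta',\delta'')$ is regular, which proves 3.

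For 4, we embed $\Xtri$ in $\fX\times\cT$ by $(r,\delta_1)$ and show that its tangent space has dimension at most $3d+4$. Put $D=\Drig(r)$. Since $H^2(\End D)=0$, the tangent space $\mathfrak{T}$ of $\fX\times\cT$ has dimension $(4d+4)+(d+1)$. Put
\[ C=\mathcal{H}om(\cR(\delta_1),D),\qquad C'=\mathcal{H}om(\cR(\delta'),D)=t^JC. \]
Both have cohomology of dimensions $(1,2d+1,0)$. By 4 of Proposition \ref{coh}, the universal version of $C$ has cohomology computed near $z$ by a map from a line bundle to a bundle of rank $2d+1$. This map vanishes on the reduced space $\Xtri$ by Lemma \ref{points}. Its derivative $o:\mathfrak{T}\to H^1(C)$ is the obstruction to deforming the map $\cR(\delta_1)\to D$.

On directions where $\delta_1$ is constant, $o$ is given by restriction:
\[ H^1(\End D)\to H^1(C')\to H^1(C). \]
The first arrow is onto, since $H^2(\mathcal{H}om(\cR(\delta''),D))=0$. The kernel of the second is a quotient of $H^0(C/t^JC)$. For $\kappa\in J$ the graded pieces of $C$ have $\kappa$-weights $-1$ and $0$, so this space has dimension at most $|J|$ by 2 of Proposition \ref{coh}. Hence $\dim\ker o\le 3d+4+|J|$.

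For $\kappa\in J$, the $\kappa$-Sen polynomial of $r$ evaluated at $\wt_\kappa(\delta_1)$ is a further function $q_\kappa$ vanishing on $\Xtri$. It remains to show that the $dq_\kappa$ are linearly independent on $\ker o$. Take any first order deformations $\widetilde\delta',\widetilde\delta''$ of $\delta',\delta''$. Since $H^2(\cR(\delta'/\delta''))=0$, the extension $D$ deforms to an extension of $\cR(\widetilde\delta'')$ by $\cR(\widetilde\delta')$. This extension is \'etale, so together with $\widetilde\delta'x^J$ it gives a vector in $\ker o$. On this vector $q_\kappa$ takes the value $\wt_\kappa(\widetilde\delta')+1-\wt_\kappa(\widetilde\delta'')$, and the first order terms of these values are arbitrary.
\end{proof}

\subsection{Semistable points}

\begin{lem}\label{noncritical}
Every irreducible component of $\Spec R_{\overline r}^{\mathrm{ss},\lambda,\mathbf{1}}[1/p]$ has a point $r$, lying on no other component, with the following properties.
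\begin{enumerate}
\item $r$ is trianguline with parameter $(\delta_1,\delta_2)=(x^{k_1}\nu_1,x^{k_2}\nu_2)$, where $k_{1,\kappa}>k_{2,\kappa}$ for all $\kappa$ and $\nu_1\ne\nu_2$ are unramified.
\item $(r,\delta_1,\delta_2)\in\Xtri$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[\S\S 2.5, 2.6, 3.3]{KisPST}, the ring is generically smooth and carries a family of filtered $(\varphi,N)$-modules. At each point, this family realizes all infinitesimal deformations of the filtered module. Let $\phi$ be the linear power of $\varphi$, and consider smooth points of the given component.

If $\phi$ has a repeated eigenvalue, then $N=0$, and we can deform $\varphi$ over $E'[X]/X^3$ so that the discriminant of $\phi$ is nonzero. If $\phi$ has distinct eigenvalues, we can keep $(\varphi,N)$ fixed and deform any Hodge line over $E'[X]/X^2$ so that it is not $\phi$-stable. Hence, on a dense open subset, $\phi$ has distinct eigenvalues and no Hodge line is $\phi$-stable. At a smooth point of this subset, a $(\varphi,N)$-stable line gives a triangulation as in 1, by \cite{Ber2}.

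For 2, note that $H^0(\cR(\delta_1/\delta_2))=0$. Near $(\delta_1,\delta_2)$, the universal cohomology is therefore computed by a map $\cO_{\cT^2}^{d+h}\to\cO_{\cT^2}^h$ in degrees $1$ and $2$, with $h\le1$. Let $\mathcal{Y}$ be the reduced space of triples consisting of two nearby characters and a cocycle in this complex. Each component of $\mathcal{Y}$ has dimension at least $3d+2$. The locus where the ratio of the two characters equals $\delta_1/\delta_2$ has dimension at most $2d+2$, and irregular ratios are isolated in $\cT$. So points with regular parameter are dense near the point of $\mathcal{Y}$ defined by $r$. On a neighborhood of that point, the tautological extension comes from a family of Galois representations \cite[Theorem 0.2]{KL}. After shrinking, this is a family of lifts of $\overline r$ through $r$. We obtain a morphism to $\fX\times\cT^2$ which sends a dense subset, and hence every point, into $\Xtri$.
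\end{proof}

\section{The patched eigenvariety}

\subsection{The global setting}\label{setting}

In this section we fix the following data.
\begin{itemize}
\item $F$ is an imaginary CM field with $\zeta_p\notin F$, and $F/F^+$ is unramified at all finite places.
\item $S$ is a finite set of finite places of $F^+$ which split in $F$. It strictly contains the set $S_p$ of $p$-adic places. For $v\in S$ we choose a place of $F$ above it, also called $v$.
\item $\rhob=\overline{r_\iota(\pi_0)}$, where $\pi_0$ is conjugate self-dual, cohomological, cuspidal and unramified outside $S$.
\item $\rhob(G_{F(\zeta_p)})$ is adequate in the sense of \cite{Tho}.
\end{itemize}
Adequacy enters only through the two theorems quoted in this subsection.

For $v\in S$, let $R_v$ be the largest reduced $\cO$-flat quotient of the lifting ring of $\rhob|_{G_{F_v}}$. Let $R_S$ be the deformation ring for conjugate self-dual deformations of $\rhob$ with multiplier $\varepsilon^{-1}$, unramified outside $S$, with local conditions $R_v$.

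\begin{thm}[{\cite[\S 3.1, Theorem A.4.1]{BLGG1}, \cite[Lemma 4.4.1]{GK}}]\label{BT}
For each $v\in S_p$ choose an irreducible component of a potentially Barsotti--Tate lifting ring of $\rhob|_{G_{F_v}}$. For each other $v\in S$ choose a component of $\Spec R_v$. Then there is a conjugate self-dual cohomological cuspidal $\pi$, unramified outside $S$, such that $r_\iota(\pi)$ lifts $\rhob$ and lies on all the chosen components.
\end{thm}

Let $G/F^+$ be the definite unitary group of rank two which is quasi-split at all finite places. Automorphic representations are transferred between $G$ and $\GL_2/F$ by \cite{Lab}. Lifts of $\rhob$ have bounded conductor at the places of $S\setminus S_p$. So we can fix a sufficiently small tame level, hyperspecial outside $S$, at which every $\pi$ of Theorem \ref{BT} occurs. Let $\widehat{S}$ be the $\rhob$-part of the completed cohomology of $G$ at this level. Put $G_p=\prod_{v\in S_p}\GL_2(F_v)$ and $K_p=\prod_{v\in S_p}\GL_2(\cO_{F_v})$, and let $B\subset G_p$ be the upper triangular subgroup, with modulus character $\delta_B$.

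A \emph{type} is a tuple $\bt=(*_v,\lambda_v,\tau_v)_{v\in S_p}$. We write $\sigma(\bt)$ for a $K_p$-stable lattice in $\bigotimes_v\sigma^{*_v}(\lambda_v,\tau_v)$. For an algebra $R$ over the rings $R_v$, we write $R(\bt)$ for its quotient cut out by $\bt$.

\begin{thm}[{\cite[Th\'eor\`emes 3.5, 3.21, Proposition 3.7]{BHS1}, \cite[Theorem 5.5]{BHS2}}]\label{patching}
There are a power series ring $S_\infty$ over $\cO$ with augmentation ideal $\mathfrak{a}$, an $S_\infty$-algebra $R_\infty=(\widehat\bigotimes_{v\in S}R_v)[[X_1,\dots,X_h]]$, and a unitary Banach representation $\Pi$ of $G_p$ with a commuting action of $R_\infty$, such that the following hold.
\begin{enumerate}
\item The dual $M_\infty$ of the unit ball of $\Pi$ is finite projective over $S_\infty[[K_p]]$. We have $\Pi[\mathfrak{a}]=\widehat S$, compatibly with a surjection $R_\infty/\mathfrak{a}\to R_S$ of algebras over the rings $R_v$.
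\item $R_\infty$ acts on $M(\bt)=M_\infty\otimes_{\cO[[K_p]]}\sigma(\bt)$ through $R_\infty(\bt)$, and $M(\bt)$ is zero or maximal Cohen--Macaulay over this ring. In particular, its support is a union of irreducible components. A point $y$ of $\fX_\infty=(\Spf R_\infty)^{\mathrm{rig}}$ is in the support if and only if $\Hom_{K_p}(\sigma(\bt)^\vee,\Pi[y])\ne0$.
\item Write $\fX_\infty=\fX^p\times\prod_{v\in S_p}(\Spf R_v)^{\mathrm{rig}}$. Let $X_p$ be the set of pairs $(y,\delta)$, with $\delta=(\delta_{v,1},\delta_{v,2})_{v\in S_p}$, such that the Jacquet module $J_B(\Pi[y]^{\mathrm{la}})$ contains the character $\delta_B\cdot\bigotimes_v(\delta_{v,1}\otimes\delta_{v,2}\varepsilon)$. Then $X_p$ is a union of irreducible components of $\fX^p\times\prod_{v\in S_p}X_{\mathrm{tri},v}$.
\item Let $(y,\delta)$ be any pair such that $m=\wt_\kappa(\delta_{v,1}/\delta_{v,2})$ is a positive integer for some $v$ and $\kappa$. Define $\delta^\kappa$ by replacing $(\delta_{v,1},\delta_{v,2})$ with $(\delta_{v,1}\kappa^{-m},\delta_{v,2}\kappa^m)$. If $(y,\delta^\kappa)\in X_p$, then $(y,\delta)\in X_p$.
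\end{enumerate}
\end{thm}

\begin{rem}\label{generic}
The construction of $\Pi$ follows \cite{CEGGPS}. Statement 2 is the usual consequence of local-global compatibility at finite level and of the equality $\dim R_\infty(\bt)=\dim S_\infty$, see \cite[Lemmas 4.17, 4.18]{CEGGPS} and \cite[\S 5]{EG1}. We also recall that an automorphic point of $R_\infty(\bt)[1/p]$ is regular, because cuspidal representations are generic \cite[\S 1.2]{All}. Such a point lies on only one component.
\end{rem}

\subsection{Descent on slopes}

\begin{lem}\label{base}
Let $(y,\delta)=(w,(z_v)_v)\in\fX^p\times\prod X_{\mathrm{tri},v}$. Suppose that each $z_v$ is special, and that its set $J$ in Proposition \ref{smooth} is empty. Then $(y,\delta)\in X_p$.
\end{lem}

\begin{proof}
The point $y$ lies on $R_\infty(\bt)$ for $\bt=(\mathrm{crys},0,\chi_{v,1}\oplus\chi_{v,2})_v$. By Theorem \ref{BT}, each component of this ring contains an automorphic point. So $M(\bt)$ has full support, by Remark \ref{generic}. Hence the smooth vectors of $\Pi[y]$ contain the principal series type of $(\chi_{v,1},\chi_{v,2})_v$. Their Jacquet module then contains a character extending $\bigotimes_v(\chi_{v,1}\otimes\chi_{v,2})$. Thus $(y,\delta')\in X_p$ for some $\delta'$ which agrees with $\delta$ on units.

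By 3 of Theorem \ref{patching} and Lemma \ref{points}, $\cR(\delta'_{v,1})$ maps nontrivially to an extension of $\cR(\delta_{v,2})$ by $\cR(\delta_{v,1})$. So $\delta'_{v,1}=\delta_{v,i}x^k$ for some $i$ and $k$. Restricting to units and using $\chi_{v,1}\ne\chi_{v,2}$, we get $i=1$ and $k=0$. Comparing determinants, $\delta'=\delta$.
\end{proof}

\begin{thm}\label{all}
We have $X_p=\fX^p\times\prod_{v\in S_p}X_{\mathrm{tri},v}$.
\end{thm}

\begin{proof}
Suppose that $(w,(z_v)_v)\notin X_p$. Choose a component $W\times\prod Z_v$ through this point. It is not contained in $X_p$. By Proposition \ref{special}, there are special points $z_v'\in Z_v$ with
\[ \sum_v\slp(z'_v)<\sum_v\slp(z_v)+\frac12. \]
Choose $w'\in W$ on no other component of $\fX^p$. By 4 of Proposition \ref{smooth}, $W\times\prod Z_v$ is the only component through $(w',(z'_v)_v)$. So this point is not in $X_p$.

Let $J_v$ be the set attached to $z'_v$ by Proposition \ref{smooth}. By Lemma \ref{base}, some $J_v$ is non-empty. By repeated use of 4 of Theorem \ref{patching}, the point $(w',((z'_v)^{J_v})_v)$ of $\fX^p\times\prod X_{\mathrm{tri},v}$ is not in $X_p$ either. The sum of its slopes is less than $\sum_v\slp(z_v)-1/2$. Iterating, we reach a point of negative slope, which contradicts Lemma \ref{points}.
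\end{proof}

\begin{cor}\label{support}
Let $\bt=(\mathrm{ss},\lambda_v,\mathbf{1})_v$ be a semistable type.
\begin{enumerate}
\item Every $\overline{\Q}_p$-point of $R_S(\bt)$ is automorphic.
\item $R_S(\bt)$ is finite over $\cO$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $M$ be the direct sum of the modules $M((*_v,\lambda_v,\mathbf{1})_v)$ over all choices of the $*_v$. Its support is a union of components of $R_\infty(\bt)$. The smooth parts of these types are the constituents of the induction to $K_p$ of the trivial character of the Iwahori subgroup. So $y$ is in the support as soon as $\Pi[y]$ has locally algebraic vectors of the given weight whose smooth part has Iwahori invariants.

On a given component, choose $y$ lying on no other component, with factors at $S_p$ as in Lemma \ref{noncritical}. Let $\delta$ be their parameters. By Theorem \ref{all}, $(y,\delta)\in X_p$. This gives a highest weight vector $f\in\Pi[y]^{\mathrm{la}}$, of dominant weight $(k_{1,\kappa},k_{2,\kappa}+1)$ in each embedding $\kappa$, which is an eigenvector in the Jacquet module.

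Apply to $f$ the $m$-th power of the lowering operator at $\kappa$, where $m=k_{1,\kappa}-k_{2,\kappa}$. If the result were nonzero, then $(y,\delta^\kappa)\in X_p$ by \cite[Proposition 4.4.4]{Em}. By Lemma \ref{points} we would get $\delta_{v,1}\kappa^{-m}=\delta_{v,i}x^k$ with $k\ge0$. This is impossible for $i=1$ since $m>0$, and for $i=2$ since $\nu_1\ne\nu_2$. So $f$ generates a finite-dimensional representation of the Lie algebra, and is locally algebraic. The smooth part of the representation it generates has an unramified character in its Jacquet module, hence has Iwahori invariants.

Thus $M$ has full support on $R_\infty(\bt)$. For a point $y$ of $R_S(\bt)$, the space $\Pi[y]\subset\widehat S$ therefore has locally algebraic vectors. These are classical automorphic forms, which proves 1. Since $M$ is finite over $S_\infty$, so is $R_\infty(\bt)$. Its quotient $R_S(\bt)$ is killed by $\mathfrak{a}$, which proves 2.
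\end{proof}

\section{Applications}

\subsection{The automorphy lifting theorem}\label{proofALT}

We prove Theorem \ref{ALT}. By \cite[Lemma 2.2.2]{BLGGT}, we may replace $F$ by a solvable CM extension over which $\rho$ stays irreducible. Such extensions exist with prescribed completions at finitely many places. Unless stated otherwise, we take them linearly disjoint from the field cut out by $\rhob$ and $\zeta_p$, as we may by \cite[Lemma 4.1.2]{CHT}.

So we may assume that $F$ is imaginary, that $F/F^+$ is unramified, that $\rho$ is semistable at $p$, and that the places which divide $p$ or at which $\rho$ or $\pi_0$ ramifies are split over $F^+$. If the original field was totally real, we take $\chi=\det\rho$. We repeat this base change whenever a modification below introduces ramification.

The representation $r_\iota(\pi_0)$ has a symmetric pairing with some multiplier $\chi_0$, by \cite{BC}. Normalize $\chi$ and $\chi_0$ to be totally odd. We first arrange that $\overline\chi=\overline\chi_0$. If this fails, the two residual pairings differ by a non-scalar operator which intertwines $\rhob$ with its twist by the totally even character $\overline\chi/\overline\chi_0$. So $\rhob=\mathrm{Ind}\,\overline\theta$ for a character of a CM quadratic extension of $F$. The operator is self-adjoint, since both pairings are symmetric. Its eigenlines are thus orthogonal, which gives $\overline\theta\,\overline\theta^c=\overline\chi$. By \cite[Lemma A.2.5]{BLGGT}, $\overline\theta$ has an algebraic lift $\theta$ with $\theta\theta^c=\chi$ and $\mathrm{Ind}\,\theta$ regular. We replace $\pi_0$ by the automorphic induction of $\theta$.

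By the same lemma, we can now twist $\rho$ and $\pi_0$ by congruent algebraic characters so that both multipliers become $\varepsilon^{-1}$. If $\rhob(G_{F(\zeta_p)})$ is adequate, we are in the setting of \S\ref{setting}, and $\rho$ is automorphic by Corollary \ref{support}.

By \cite[Proposition A.2.1]{BLGG1}, adequacy holds except possibly when $p=5$ and the projective image is $\PSL_2(\F_5)$ or $\PGL_2(\F_5)$. For these two images the only condition in question is the vanishing of $H^1(\ad^0)$. It holds for $\PGL_2(\F_5)$. Indeed, $H^1$ of a Sylow $5$-subgroup is a line on which the diagonal torus acts by the square of a root, and this character is nontrivial. So only $\PSL_2(\F_5)$ remains.

\subsection{The icosahedral case for $p=5$}

This subsection is not needed for Theorem \ref{ALT} when $p\ge7$. Its first lemma holds for all $p\ge 5$.

\begin{lem}\label{descent}
Let $F$ be imaginary and let $\rho$ satisfy conditions 1 and 4 of Theorem \ref{ALT}. Then $\rhob\cong\rhob^+|_{G_F}\otimes\overline\omega$ for a totally odd representation $\rhob^+$ of $G_{F^+}$ and a character $\overline\omega$ of $G_F$.
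\end{lem}

\begin{proof}
Write the residual pairing as $(y,y')\mapsto\det(y,Ay')$. Symmetry means that $A$ has trace zero, so $A$ has order two in $\PGL_2$. By equivariance, $c\mapsto A$ extends the projectivization of $\rhob$ to $G_{F^+}$. The pairings attached to the other complex conjugations are also symmetric, since $\chi$ is constant on them. So they too have nontrivial image. By Tate's theorem, the projective representation lifts to $\GL_2(\overline\F_p)$.
\end{proof}

Now let $p=5$, and suppose that $\rhob(G_{F(\zeta_5)})$ has projective image $\PSL_2(\F_5)$. We show that Theorems \ref{BT} and \ref{patching} still hold after a base change. Section 5 then applies unchanged, and this completes the proof of Theorem \ref{ALT}.

\emph{Passage to $F^+$.} Let $\omega$ be the Teichm\"uller lift of $\overline\omega$, and let $\psi$ be the lift of $\det\rhob^+$ such that $\psi\varepsilon$ has finite order prime to $5$. Since $\rhob$ has no self-twist, $\psi\omega\omega^c=\varepsilon^{-1}$ on $G_F$. A conjugate self-dual lift $r$ of $\rhob$ has determinant $\psi\omega^2\nu^2$ for a unique $\nu$ with trivial reduction. We have $\nu\nu^c=1$, and $r\otimes(\omega\nu)^{-1}$ is invariant under $c$. Take for $r$ an automorphic lift of weight $\lambda=0$, which exists by the usual congruence between weights on $G$. Then $\nu$ has finite order, and quadratic descent shows that $\rhob^+$ is modular.

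\emph{An ordinary lift.} By base change, we may assume that $\rhob^+$ and $\omega$ are unramified outside $S$ and that $\rhob^+$ is trivial at the $5$-adic places. The projective image of $\rhob^+(G_{F^+(\zeta_5)})$ normalizes $\PSL_2(\F_5)$, so there are two cases.
\begin{itemize}
\item It is $\PGL_2(\F_5)$. Then this group is adequate, and $\rhob^+$ has an ordinary modular lift by \cite[Theorem 2.1.2]{BLGG2}.
\item It is $\PSL_2(\F_5)$. Then we adjoin $\sqrt5$ to $F^+$ and $F$, after which $\rhob^+$ itself has projective image $\PSL_2(\F_5)$. It lifts to a totally odd icosahedral Artin representation with the same kernel, which is modular of weight one by \cite{PS}. This form is ordinary.
\end{itemize}
In both cases Hida theory \cite{Wil} gives an ordinary modular lift of parallel weight two which is a ramified principal series at every $5$-adic place.

\emph{Theorem \ref{BT}.} We use \cite[Proposition 3.1.5, Corollary 3.1.7]{Gee}. This result applies to a modular $\rhob^+$ which is irreducible over $F^+(\zeta_5)$ and has an ordinary lift as above, provided that $[F^+(\zeta_5):F^+]\ne2$ when the projective image is $\PGL_2(\F_5)$. It gives a modular lift $\rho^+$ of determinant $\psi$, unramified outside $S$, on any prescribed local components which are potentially Barsotti--Tate at $5$.

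On each component chosen in Theorem \ref{BT}, take a point lying on no other, and write it as $\rho_v^+\otimes\omega\nu_v$ with $\det\rho_v^+=\psi$ and $\overline\nu_v=1$. The character $\nu_v$ has finite order on inertia. Since $\zeta_5\notin F$, the minus part of $\cO_F^\times\otimes\Z_5$ vanishes. So class field theory gives a character $\nu$ of $5$-power order, unramified outside $S$, with $\nu\nu^c=1$ and equal to $\nu_v$ on inertia for all $v\in S$. Choose $\rho^+$ on components through the $\rho_v^+$. Then $\rho^+|_{G_F}\otimes\omega\nu$ is the required automorphic lift, because components are stable under unramified twists with trivial reduction.

\emph{Theorem \ref{patching}.} In its proof, adequacy is used only to find Taylor--Wiles primes \cite[Proposition 4.4]{Tho}. Let $L/F$ be the field cut out by $\ad\rhob$. The one condition which fails, the vanishing of $H^1(\ad^0)$, serves there only to prove
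\[ H^1\big(\mathrm{Gal}(L(\zeta_{5^n})/F^+),\ad\rhob(1)\big)=0. \]
We check this directly. In the first case above $[F(\zeta_5):F]=4$, while the largest abelian subextension of $L/F$ has degree at most two. In the second, $\mathrm{Gal}(L/F)$ is perfect and $\zeta_5\notin F$. So $\zeta_5\notin L$ in both. The prime-to-$5$ part of $\mathrm{Gal}(L(\zeta_{5^n})/L)$ is then a normal subgroup acting on $\ad\rhob(1)$ by nontrivial scalars, and all the cohomology vanishes. \qed

\subsection{Potential automorphy and the Breuil--M\'ezard conjecture}

\begin{proof}[Proof of Theorem \ref{PA}]
Take $\rhob^+$ as in Lemma \ref{descent}, or $\rhob^+=\rhob$ if $F$ is totally real. By Taylor's potential modularity theorem \cite{Tay}, in the form of \cite[Theorem 5.1.1]{Sno}, $\rhob^+$ becomes modular over a totally real Galois extension $F'/F^+$ which is linearly disjoint from any given finite extension. By base change and twisting, $\rho|_{G_{FF'}}$ satisfies all the hypotheses of Theorem \ref{ALT}. If $FF'$ is totally real, we finish with a further imaginary quadratic base change.
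\end{proof}

\begin{proof}[Proof of Theorem \ref{BM}]
We follow the argument of \cite{KisFM, GK, EG1}. By \cite[Corollary A.7, \S 5]{EG1}, there are $F$, $S$ and $\rhob$ as in \S\ref{setting} with the following properties. For all $v\in S_p$ we have $F_v\cong K$ and $\rhob|_{G_{F_v}}\cong\overline r$. The set $S\setminus S_p$ consists of one place $v_1$, at which all lifts are unramified and $R_{v_1}$ is formally smooth. Fix $v_0\in S_p$. At the other $p$-adic places, fix a potentially Barsotti--Tate type with nonzero lifting ring. Let $\bt$ be the type given by these choices and by $(*,\lambda,\tau)$ at $v_0$.

Choose a solvable CM extension $F'/F$, preserving the hypotheses of \S\ref{setting}, over which the inertial types become trivial. By \cite[Lemma 1.2.3]{BLGGT}, $R_S(\bt)$ is finite over a semistable deformation ring of $\rhob|_{G_{F'}}$. So it is finite over $\cO$ by Corollary \ref{support}. For each component of $R_\infty(\bt)$, the corresponding quotient of $R_S(\bt)$ has positive dimension \cite[Proposition 1.5.1]{BLGGT}. It therefore has a $\overline\Q_p$-point, which is automorphic by Theorem \ref{ALT}.

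This point is regular, so $M(\bt)$ is free near it. By multiplicity one for $G$ and for types, the rank is the dimension of the invariants of the level at $v_1$ in an unramified principal series. This positive number does not depend on $\bt$ or on the component. Hence
\[ e(M(\bt)/\varpi)=C\cdot e(R^{*,\lambda,\tau}_{\overline r}/\varpi), \]
with $C>0$ independent of $(*,\lambda,\tau)$. Here multiplicities of modules are taken in dimension $\dim S_\infty-1$. Since $M_\infty$ is projective, the left side is additive in the reduction of $\sigma^*(\lambda,\tau)$. So the formula of the theorem holds with certain rational numbers $\mu_k'$ in place of $\mu_k(\overline r)$. The reductions of the $\sigma^{\mathrm{crys}}(0,\tau)$ span the rational Grothendieck group \cite[proof of Lemma 4.5.2]{GK}, so $\mu'_k=\mu_k(\overline r)$.
\end{proof}

\end{document}
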